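# Sub-Wavelength Plasmonic Crystals: Arbitrary Effective Properties and the Sharp Loss Threshold for Negative Refraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how small the loss of a metal must be for a sub-wavelength crystal of that metal to act as a magnetic medium. Let $\eta=2\pi d/\lambda$, where $d$ is the period and $\lambda$ the vacuum wavelength. Take one non-magnetic metal whose permittivity has a prescribed negative real part. If its loss tangent is $o(\eta)$, then every passive reciprocal constitutive law is the effective law, as $\eta\to0$, of periodic arrays of balls of this metal in vacuum. Isotropic negative-index laws are included. The convergence holds for the three-dimensional Maxwell scattering problem on arbitrary Lipschitz samples, and no large permittivity is needed. If the loss tangent is small but large compared with $\eta$, then for every cell geometry any effective law with invertible permittivity has the permeability of vacuum and no magneto-electric coupling. The construction embeds an electrical network in the period cell. The obstruction follows from a div–curl argument for lattice averages.

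**Keywords:** Meta-material, Plasmonic crystal, Negative index, Artificial magnetism, Effective property, Homogenization

## 1. Introduction

A plasmonic crystal is a periodic arrangement of a metal in a dielectric host, here vacuum. Neither component is magnetic. Below the plasma frequency $\omega_p$, and for small collision rate $\nu$, the Drude permittivity

$$\epsilon(\omega)=1-\frac{\omega_p^2}{\omega(\omega+i\nu)}\tag{1.1}$$

has negative real part. The crystal then has electrostatic resonances however small its period $d$ is. Shvets & Urzhumov (2004) proposed that these resonances can make the effective permittivity and permeability negative together, at moderately small values of

$$\eta=\omega d/c=2\pi d/\lambda .$$

Fortes, Lipton & Shipman (2010) began the rigorous study of this proposal. For rods of fixed shape and $\omega_p=c/d$, they expanded the first band in a convergent power series and found both effective properties to be positive for small $\eta$. The resonant regime lies beyond their radius of convergence. This leaves a basic question: can a crystal made of one metal be a homogeneous negative-index medium as $\eta\to0$, and how good must the metal be?

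Rigorous derivations of artificial magnetism have used components with permittivity of order $\eta^{-2}$ or larger. This is so for dielectric resonators (Bouchitté & Felbacq 2004; Bouchitté *et al.* 2017) and for split rings (Kohn & Shipman 2008; Bouchitté & Schweizer 2010). It is also so for the double-negative media of Chen & Lipton (2013) and Lamacz & Schweizer (2016). The hybrid dimers of Cao *et al.* (2026) contain a high-contrast dielectric, and Ammari *et al.* (2019) use a chiral background.

The closest realizability result is that of Milton (2010). He obtains every real symmetric pair $(\epsilon_{\rm eff},\mu_{\rm eff})$ by hierarchical lamination of two high-contrast meta-materials of extremely low loss, one of which already has a negative permeability eigenvalue. In the physics literature, Merlin (2009) ties high-frequency magnetism to a refractive index at least of order $\lambda/d$. Zhou *et al.* (2005) find numerically that the permeability of metallic split rings ceases to be negative when the rings are scaled down.

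We prove the following dichotomy for a metal whose permittivity tends to an arbitrary negative number. Let $\tau=\operatorname{Im}\epsilon/|\operatorname{Re}\epsilon|$ be its loss tangent.

1. If $\tau/\eta\to0$, then *every passive reciprocal medium is an effective medium of crystals of this metal* (Theorem 2.1).
2. If $\tau/\eta\to\infty$, then *every effective medium with invertible permittivity is non-magnetic*, whatever the geometry (Theorem 2.2).

Thus high contrast is not necessary for a negative index, and the threshold is linear in $d/\lambda$. The usual estimate for a ring resonator suggests otherwise. At bounded permittivity, a current loop of size $\eta$ contributes about $\eta^2/\tau$ to the permeability, so that $\tau\lesssim\eta^2$ appears to be required.

Our crystals do not sense the magnetic flux through a loop. Each cell amplifies its electric field and passes the result to its neighbors, which form a discrete curl from it. Power crosses the crystal along these connections. Their voltages and currents are both of size about $\eta^{-1/2}$, so the dissipation is about $\tau/\eta$. Theorem 2.2 shows that no other design does better.

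Several ideas in the construction come from earlier work. Lumped optical elements are due to Engheta *et al.* (2005). Insulators and connectors of very small and very large permittivity were studied by Silveirinha *et al.* (2008). Alù & Engheta (2007) proposed plasmonic transmission-line networks as negative-refraction media that tolerate loss. Networks with prescribed response are used by Camar-Eddine & Seppecher (2002) and Milton & Seppecher (2008, 2010). What is new here is the particular network, its homogenization up to the boundary of an arbitrary sample, and the matching obstruction.

Our period cells are three-dimensional, depend on $\eta$, and have features much finer than the period. We give no bound on the number of balls per cell, and we make no claim about the circular rods of Shvets & Urzhumov.

## 2. Mathematical Formulation and Background

We take $c/\omega$ as the unit of length, so that the period is $\eta$. The time dependence is $e^{-i\omega t}$. Dot products are bilinear, $B_L$ is the ball of radius $L$ about the origin, and $\mathbf e_1,\mathbf e_2,\mathbf e_3$ are the coordinate vectors.

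Let $Q=(0,1)^3$ and $Q_j=\eta(j+Q)$ for $j\in\mathbb Z^3$. For a bounded open set $\Omega$, put $\mathcal J=\{j:Q_j\subset\Omega\}$, and let $\Omega_\eta$ be the union of the closures of these cells. A *crystal* consists of a measurable set $P_\eta\subset Q$ and a number $\epsilon_\eta$ with $\operatorname{Im}\epsilon_\eta>0$. The sample of shape $\Omega$ has permittivity $a=\epsilon_\eta$ on $\bigcup_{j\in\mathcal J}\eta(j+P_\eta)$, and $a=1$ elsewhere.

A *source* is a compactly supported field $f\in H^1(\mathbb R^3)^3$. Its support may meet $\Omega$. The electric field $E=E_\eta\in H_{\rm loc}(\operatorname{curl})$ is the outgoing solution of

$$D-\operatorname{curl}\operatorname{curl}E=f,\qquad D=aE .\tag{2.1}$$

With $E^\infty$ denoting the far-field pattern, it satisfies

$$\int\operatorname{Im}a\,|E|^2+\|E^\infty\|^2_{L^2(S^2)}=\operatorname{Im}\int f\cdot\bar E .\tag{2.2}$$

Let $G$ be the outgoing inverse of $\operatorname{curl}\operatorname{curl}-1$. It maps $L^2$ fields supported in a fixed ball boundedly into $H_{\rm loc}(\operatorname{curl})$, and $\operatorname{Im}\int Gp\cdot\bar p\ge0$. In terms of $p=(a-1)E$, equation (2.1) reads

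$$E=G(p-f),\qquad (a-1)^{-1}p-Gp=-Gf\quad\text{on }\{a\ne1\}.\tag{2.3}$$

By the Lax–Milgram lemma it is uniquely solvable whenever $a$ is bounded, the set $\{a\neq1\}$ is bounded, and $\operatorname{Im}a$ has a positive lower bound on that set. For standard facts about outgoing fields we refer to Monk (2003).

A *law* is a complex symmetric $6\times6$ matrix $M$ with $\operatorname{Im}M\ge0$. Its $3\times3$ blocks are denoted by $M_{11},M_{12},M_{21},M_{22}$. It represents the constitutive relation $(D,-iH)=M(E,\operatorname{curl}E)$. Symmetry expresses reciprocity, and the inequality expresses passivity. A medium without magneto-electric coupling has

$$M=\operatorname{diag}(\epsilon_{\rm eff},-\mu_{\rm eff}^{-1}).$$

Let $M_\Omega=M$ in $\Omega$ and $M_\Omega=\operatorname{diag}(I,-I)$ outside. The effective problem is to find an outgoing $E\in H_{\rm loc}(\operatorname{curl})$ such that

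$$\int M_\Omega(E,\operatorname{curl}E)\cdot(\phi,\operatorname{curl}\phi)=\int f\cdot\phi\qquad\text{for all }\phi\in C_c^\infty(\mathbb R^3)^3 .\tag{2.4}$$

This is the Maxwell system with the usual transmission conditions on $\partial\Omega$.

We call $M$ *strictly passive* if $\operatorname{Im}M>0$. In that case (2.4) has at most one solution. Indeed, for $f=0$ the energy identity gives $E=\operatorname{curl}E=0$ in $\Omega$, so $E$ is an entire outgoing vacuum field and vanishes. Existence is part of Theorem 5.1. We call this solution the *effective field*.

For any other law, the effective field is defined by limiting absorption. It is the weak $H_{\rm loc}(\operatorname{curl})$ limit, as $\delta\downarrow0$, of the effective fields for $M+i\delta I$, whenever that limit exists.

A family of crystals *realizes* $M$ if $E_\eta\to E$ in $H^{-1}_{\rm loc}(\mathbb R^3)$ for every bounded Lipschitz domain $\Omega$ and every source for which the effective field $E$ exists. The crystals may not depend on $\Omega$ or $f$. Outside $\bar\Omega$ the difference $E_\eta-E$ solves the vacuum equations. Hence it tends to zero there in $C^\infty_{\rm loc}$, and the far fields converge.

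**Theorem 2.1 (Realization).** *Suppose that $\operatorname{Re}\epsilon_\eta\le-c_0<0$ and*

$$0<\tau_\eta:=\frac{\operatorname{Im}\epsilon_\eta}{|\operatorname{Re}\epsilon_\eta|}=o(\eta).$$

*Then every law $M$ is realized by a family of crystals $(P_\eta,\epsilon_\eta)$ in which each $P_\eta$ is a finite union of disjoint closed balls.*

**Theorem 2.2 (Obstruction).** *Suppose that*

$$g_\eta:=\frac{\operatorname{Im}\epsilon_\eta}{|\epsilon_\eta-1|^2}\quad\text{satisfies}\quad g_\eta/\eta\to\infty .$$

*If a family of crystals $(P_\eta,\epsilon_\eta)$ realizes a law $M$ with $\det M_{11}\neq0$, then $M_{22}=-I$ and $M_{12}=M_{21}=0$.*

When $\epsilon_\eta$ tends to a negative number, $g_\eta$ and $\tau_\eta$ are comparable. The two theorems then give the dichotomy of section 1.

The rest of the paper is organized as follows. Section 3 shows that mixtures of the metal with vacuum supply all the circuit elements we need. Section 4 assembles them into a period cell. Section 5 homogenizes the resulting medium and proves Theorem 2.1. Section 6 proves Theorem 2.2, and section 7 specializes to Drude metals.

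## 3. Composites of Metal and Vacuum

Fix $\epsilon$ with argument $\vartheta\in(0,\pi)$. After multiplication by $e^{-i\vartheta/2}$, functions with values in $\{1,\epsilon\}$ are uniformly coercive, so the theory of H-convergence applies (Murat & Tartar 1997; see Milton 2002 for complex moduli). We use these standard facts.

- The coefficients lie in a class of uniformly coercive tensor fields on which H-convergence is compact and metrizable.
- H-convergence is local, and it is implied by convergence almost everywhere.
- Let scalar coefficients $a_n$ H-converge to a scalar $a$. Let $E_n\rightharpoonup E$ in $L^2$, with $\operatorname{curl}E_n$ and $\operatorname{div}(a_nE_n)$ bounded in $L^2$. Then the div–curl lemma gives $a_nE_n\rightharpoonup aE$, and $a_n|E_n|^2\to a|E|^2$ in distributions.

Let $\mathcal G(\epsilon)$ be the set of complex constants that are H-limits of functions with values in $\{1,\epsilon\}$. It lies in the half-plane $\operatorname{Re}(e^{-i\vartheta/2}z)>0$. By locality, every piecewise constant function with values in $\mathcal G(\epsilon)$ is also such a limit.

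The coated-sphere assemblage of Hashin & Shtrikman (1962), with core $z_1$, coating $z_2$ and core fraction $\theta$, has effective permittivity

$$F(z_1,z_2,\theta)=z_2\,\frac{(1+2\theta)z_1+2(1-\theta)z_2}{(1-\theta)z_1+(2+\theta)z_2}.$$

Hence $F(z_1,z_2,\theta)\in\mathcal G(\epsilon)$ for $z_1,z_2\in\mathcal G(\epsilon)$ and $0\le\theta\le1$. As $\theta$ increases, this value moves from $z_2$ to $z_1$.

**Lemma 3.1.** *There is a constant $C_0$, depending only on $c_0$, such that if $\operatorname{Re}\epsilon\le-c_0$ and $\tau=\operatorname{Im}\epsilon/|\operatorname{Re}\epsilon|>0$, then*

$$\{z:\ \operatorname{Im}z\ge C_0\tau(1+|z|^2)\}\subset\mathcal G(\epsilon).$$

*Proof.* The set on the left is empty unless $\tau\le1/(2C_0)$, so we may assume that $\tau$ is small. Write $\epsilon=x(1-i\tau)$ with $x$ real, and put $c_1=\min(c_0,1/4)$.

We first find $\epsilon_1\in\mathcal G(\epsilon)$ and $x_1\in[-1/4,-c_1]$ with $\epsilon_1=x_1+O(\tau)$. If $x\ge-1/4$, take $\epsilon_1=\epsilon$. If $-1\le x<-1/4$, choose $\theta$ with $F(x,1,\theta)=-1/4$ and take $\epsilon_1=F(\epsilon,1,\theta)$. The denominator here has real part at least $1$.

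If $x<-1$, choose $\theta$ with

$$F(1,x,\theta)=\frac{1+2\theta+2(1-\theta)x}{2+\theta+(1-\theta)/x}=-\frac14 .$$

The denominator lies in $[1,3]$, and therefore $(1-\theta)|x|\le2$. Replacing $x$ by $\epsilon$ changes the numerator and the denominator by $O(\tau)$. Take $\epsilon_1=F(1,\epsilon,\theta)$.

Now let $\Gamma(z)$ be the loop formed by $\theta\mapsto F(z,1,\theta)$ followed by $\theta\mapsto F(1,z,\theta)$. For $z=x_1$ both arcs are real Möbius paths. The first has positive denominator, and it runs from $1$ to $x_1$ through $0$. The second has negative numerator and a denominator that changes sign, so it returns from $x_1$ to $1$ through $\infty$. Thus $\Gamma(x_1)$ traverses $\mathbb R\cup\{\infty\}$ once.

On neither arc do the numerator and denominator vanish together. By compactness, $\Gamma(\epsilon_1)$ is uniformly within chordal distance $O(\tau)$ of $\Gamma(x_1)$. Under the map $\zeta=(z-i)/(z+i)$ it therefore winds once around every point with $1-|\zeta|^2\ge C\tau$.

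The homotopy $(z,\theta)\mapsto F(z,1,\theta)$ contracts $\Gamma(\epsilon_1)$ to a point within $\mathcal G(\epsilon)$, and $-i\notin\mathcal G(\epsilon)$. So all these points lie in the image of $\mathcal G(\epsilon)$. Finally, $1-|\zeta|^2\ge2\operatorname{Im}z/(1+|z|^2)$ when $\operatorname{Im}z>0$. ∎

**Lemma 3.2.** *Let $U\subset \bar B_L$ be a finite union of cubes. Let $a_n$ take values in $\{1,\epsilon\}$, equal $1$ outside $U$, and H-converge to a scalar $a$ with $\inf_U\operatorname{Im}a>0$. Then the corresponding solutions of (2.1) converge in $H^{-1}(B_L)$, uniformly for $f$ in the unit ball of $H^1_0(B_L)$.*

*Proof.* It suffices to show that $f_n\rightharpoonup f$ in $H_0^1(B_L)$ implies $E_n\rightharpoonup E$ in $L^2(B_L)$. If $E_n$ is bounded in $L^2(B_L)$, then it is bounded in $H_{\rm loc}(\operatorname{curl})$ by (2.3). Also $\operatorname{div}(a_nE_n)=\operatorname{div}f_n$. By the third fact above, every weak limit solves (2.1) with coefficient $a$, and so equals $E$.

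If the norms tend to infinity along a subsequence, divide by them. The same argument gives the weak limit $0$, and $a_n|E_n|^2\to0$ in distributions. Coercivity then gives $E_n\to0$ in $L^2(B_L)$, a contradiction. ∎

## 4. Construction of the Period Cell

Let $M$ be strictly passive, and write

$$M+\operatorname{diag}(0,I)=A+iS^2 ,$$

with $A$ and $S$ real symmetric and $S>0$. Choose $\gamma=\gamma(\eta)$ with $\eta^2\ll\gamma\ll\eta$, and set $t=(\gamma\eta)^{1/4}$ and $s=\eta/t$. Then

$$s,\ t,\ \eta\gamma^{-1/2}\to0,\qquad \frac{\gamma^{1/2}}{t}=\frac{\eta^{1/2}}{s}=\Big(\frac\gamma\eta\Big)^{1/4}\to0 .\tag{4.1}$$

### (a) The Network

Each cell has 31 nodes, forming a set $\mathcal A$. With $l,n\in\{1,2,3\}$, they are:

- a *ground* $0$ and three *terminals* $v_l$;
- three *signals* $\sigma_n$ and nine *receivers* $\sigma_{ln}$;
- fifteen *interior* nodes $q_n,\ m_n,\ b_n,\ r_1,\dots,r_6$.

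Terminal $v_l$ of cell $j$ will touch the ground of cell $j+\mathbf e_l$. Receiver $\sigma_{ln}$ of cell $j$ will touch signal $\sigma_n$ of cell $j+\mathbf e_l$.

A *state* is a vector $X\in\mathbb C^{\mathcal A}$ with $X_0=0$. We denote its coordinates by the names of the nodes, so that $v,\sigma,q,m,b\in\mathbb C^3$ and $r\in\mathbb C^6$. Put

$$Z=(v,b),\qquad \delta_l(X)=(\sigma_{ln}-v_l-\sigma_n)_{n=1}^3,\qquad \mathcal C(X)=\sum_l\mathbf e_l\times\delta_l(X).$$

Define a symmetric bilinear form on states by

$$\mathcal L(X,X)=2q\cdot(v-s\sigma)+2m\cdot(\mathcal C(X)-tb)+AZ\cdot Z+2r\cdot SZ+i\,r\cdot r .\tag{4.2}$$

The nodes $q$ and $m$ act as Lagrange multipliers. The first makes $\sigma$ an amplified copy of $v$, and the second makes $b$ the discrete curl of $v$. Eliminating $r$ turns the last three terms into $(A+iS^2)Z\cdot Z$.

Let $\mathcal L_{\alpha\beta}$, for $\alpha,\beta\ne0$, be the matrix of this form. Put $C_{\alpha\beta}=-\mathcal L_{\alpha\beta}$ for $\alpha\ne\beta$, and $C_{0\alpha}=\sum_\beta\mathcal L_{\alpha\beta}$. Then

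$$\mathcal L(X,Y)=\sum_{\{\alpha,\beta\}\subset\mathcal A}C_{\alpha\beta}(X_\alpha-X_\beta)(Y_\alpha-Y_\beta).\tag{4.3}$$

These capacitances are bounded independently of $\eta$. They are real, except that $\operatorname{Im}C_{0r_k}=1$ for $k=1,\dots,6$.

### (b) The Geometry

Inside each face $y_l=0$ of $Q$, choose four disjoint closed squares and label them $0,\sigma_1,\sigma_2,\sigma_3$. Label their translates by $\mathbf e_l$ with $v_l,\sigma_{l1},\sigma_{l2},\sigma_{l3}$. Choose disjoint closed cubes $T_{\alpha\beta}\subset Q$ of a common side $\ell$, one for each pair of nodes. Label two opposite faces of $T_{\alpha\beta}$ with $\alpha$ and $\beta$.

Attach a short straight bar to every labeled square, and join the bars that have the same label by thin tubes. In three dimensions the tubes can avoid one another. We obtain disjoint sets $K_\alpha\subset\bar Q$, each the closure of a connected Lipschitz domain, such that $K_\alpha$ meets $\partial Q$ and the cubes exactly in the squares labeled $\alpha$. This geometry is independent of $\eta$ and $M$.

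The *circuit medium* has the permittivity

$$a=\begin{cases} i/\gamma&\text{in the conductors }K_\alpha,\\ C_{\alpha\beta}/\ell+i\gamma&\text{in the capacitors }T_{\alpha\beta},\\ i\gamma&\text{in the rest of the cell (the insulator),}\end{cases}\tag{4.4}$$

scaled to each cell of $\Omega_\eta$, and $a=1$ outside $\Omega_\eta$. For some $c_2>0$ depending on $M$, the values in (4.4) satisfy

$$\operatorname{Im}a\ge c_2\gamma(1+|a|^2).\tag{4.5}$$

Fix real Lipschitz functions $\theta_\alpha$ on $\bar Q$ as follows. The function $\theta_\alpha$ equals $1$ on $K_\alpha$, is affine on each $T_{\alpha\beta}$, and vanishes on all other conductors and capacitors. For interior nodes it has compact support in $Q$. Note that $\sum_\alpha\theta_\alpha=1$ on the conductors and capacitors.

Let $\mathcal A'$ consist of the ground, the signals and the interior nodes. For $\alpha\in\mathcal A'$ we also fix a Lipschitz function $\Theta_\alpha$ on $\mathbb R^3$, supported in $(-1,2)^3$. For interior nodes, $\Theta_\alpha=\theta_\alpha$. For the others we prescribe the values on the conductors and capacitors of the infinite lattice:

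- $\Theta_0$ equals $\theta_0$ in $Q$ and the translate of $\theta_{v_l}$ in $Q-\mathbf e_l$;
- $\Theta_{\sigma_n}$ equals $\theta_{\sigma_n}$ in $Q$ and the translate of $\theta_{\sigma_{ln}}$ in $Q-\mathbf e_l$;
- both vanish on the conductors and capacitors of all other cells.

A superscript $j$ denotes the copy of a set or function under the map $y\mapsto\eta(j+y)$.

## 5. Proof of Convergence

In subsection (a) we state the homogenization theorem for the circuit medium. In (b) we derive the network equations from (2.1). In (c) we identify the macroscopic field, and in (d) we construct oscillating test fields. Subsections (e) and (f) complete the proofs.

### (a) Homogenization of the Circuit Medium

Let $\mathcal O_L$ be the class of nonempty open sets $\Omega\subset B_L$ such that

$$\int_{\operatorname{dist}(x,\partial\Omega)<\delta}|\phi|^2\le L\delta\,\|\phi\|^2_{H^1(\mathbb R^3)}\qquad(0<\delta\le1,\ \phi\in H^1(\mathbb R^3)).\tag{5.1}$$

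Every bounded Lipschitz domain belongs to $\mathcal O_L$ for all large $L$.

**Theorem 5.1.** *Let $M$ be strictly passive. For $\Omega\in\mathcal O_L$ and $f\in H^1_0(B_L)$, problem (2.4) has a unique solution. The solution of (2.1) for the circuit medium converges to it in $H^{-1}(B_L)$ as $\eta\to0$, uniformly for $\Omega\in\mathcal O_L$ and $\|f\|_{H^1}\le1$.*

In subsections (b)–(e), $E$ is the solution for the circuit medium. The constants implied by $\lesssim$ and $O$, and the rates in $o(1)$, are independent of $\Omega\in\mathcal O_L$ and of $f$.

We write $\|\cdot\|_U$ for the $L^2(U)$ norm and $\langle\cdot\rangle_U$ for the mean over $U$. A sequence indexed by cells is identified with a step function, so that $\|Y\|^2=\eta^3\sum_j|Y(j)|^2$. The forward difference quotient with step $\eta\mathbf e_l$ is $\partial^\eta_l$. The unions of the conductors, capacitors and insulators in $\Omega_\eta$ are $\Omega_K$, $\Omega_T$ and $\Omega_I$.

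### (b) The Network Equations: Stability Estimates

Let $B=B_{L+5}$ and $B'=B_{L+4}$. Put

$$W^2=\int\operatorname{Im}a\,|E|^2,\qquad N=W+\|E\|_{B\setminus\Omega_\eta}+\|\operatorname{curl}E\|_B+\|f\|_{H^1},\qquad \widetilde W=W+\eta\gamma^{-1/2}N .$$

Thus $\widetilde W\lesssim N$ and $\eta N\le\gamma^{1/2}\widetilde W$. From (4.4) and (4.5),

$$\|E\|_{\Omega_\eta}+\|D\|_{\Omega_\eta}\lesssim\gamma^{-1/2}W,\qquad \|E\|_{\Omega_K}+\|D\|_{\Omega_I}\lesssim\gamma^{1/2}W .\tag{5.2}$$

Since $\operatorname{div}D=\operatorname{div}f$, every compactly supported $\psi\in H^1$ satisfies

$$\Big|\int D\cdot\nabla\psi\Big|\lesssim N\|\psi\| .\tag{5.3}$$

In $B$ write $E=\nabla u+w$, where $w$ depends linearly on $\operatorname{curl}E$ and $\|w\|_{H^1(B)}\lesssim\|\operatorname{curl}E\|_B$ (Amrouche *et al.* 1998). Let $w_j=\langle w\rangle_{Q_j}$, and define the local potentials

$$u_j=u+w_j\cdot(x-\eta j).$$

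Let $Q_j^*$ be the cube formed by $Q_j$ and its 26 neighbors. The Poincaré inequality, summed over the cells that meet $B'$, gives

$$\Big(\sum_j\|E-\nabla u_j\|^2_{Q_j^*}\Big)^{1/2}+\|w_{j+\mathbf e_l}-w_j\|\lesssim\eta N\le\gamma^{1/2}\widetilde W .\tag{5.4}$$

For $j\in\mathcal J$ define the state $X(j)$ by

$$X_\alpha(j)=\eta^{-1}\big(\langle u_j\rangle_{K^j_\alpha}-\langle u_j\rangle_{K^j_0}\big).$$

From now on $v,\sigma,q,m,b,r,Z$ denote the coordinates of this state. By the Poincaré inequality on $Q_j$,

$$\|X\|\lesssim\gamma^{-1/2}\widetilde W .\tag{5.5}$$

We also use the scaled trace inequality. If $U$ is a conductor or a whole cell, and $\Sigma\subset\partial U$ is a copy of one of the labeled squares, then

$$\eta^{-1}|\langle h\rangle_\Sigma-\langle h\rangle_U|\lesssim\eta^{-3/2}\|\nabla h\|_U .\tag{5.6}$$

For states $Y(j)$, $j\in\mathcal J$, define $F_Y=\eta\sum_\alpha Y_\alpha(j)\nabla\theta^j_\alpha$ in $Q_j$. This field vanishes in the conductors.

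**Lemma 5.2.** *For every sequence of states $Y$,*

$$\int_{\Omega_T}D\cdot F_Y=\eta^3\sum_{j\in\mathcal J}\mathcal L(X(j),Y(j))+O(\gamma^{1/2}\widetilde W\|Y\|).$$

*Proof.* In $T^j_{\alpha\beta}$ we have $F_Y=\ell^{-1}(Y_\beta-Y_\alpha)\mathbf n$, where $\mathbf n$ is the unit vector from face $\alpha$ to face $\beta$. The mean of $\mathbf n\cdot\nabla u_j$ over this cube is the difference of the two face means of $u_j$, divided by $\eta\ell$. By (5.6), (5.2) and (5.4), the mean of $\mathbf n\cdot E$ is therefore $\ell^{-1}(X_\beta-X_\alpha)$, up to a sequence of norm $O(\gamma^{1/2}\widetilde W)$.

Multiply by $(C_{\alpha\beta}/\ell+i\gamma)\,\eta^3\ell^2(Y_\beta-Y_\alpha)$, sum, and use (4.3). By (5.5), the term containing $i\gamma$ is absorbed in the error. ∎

**Lemma 5.3.** *We have*

$$\|v-s\sigma\|+\|\mathcal C(X)-tb\|+\|SZ+ir\|\lesssim\gamma^{1/2}\widetilde W,\tag{5.7}$$

$$\|Z\|+\|r\|\lesssim\widetilde W,\tag{5.8}$$

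$$\Big|\int_{\Omega_\eta}D\cdot\bar E\Big|\lesssim\widetilde W^2 .\tag{5.9}$$

*Proof.* Let $Y$ vanish except at interior nodes, and take $\psi=\eta\sum_{j,\alpha}Y_\alpha(j)\theta_\alpha^j$ in (5.3). Then $\|\psi\|\lesssim\eta\|Y\|$, and the insulator contributes $O(\gamma^{1/2}W\|Y\|)$. Lemma 5.2 gives

$$\eta^3\Big|\sum_j\mathcal L(X,Y)\Big|\lesssim\gamma^{1/2}\widetilde W\|Y\|.$$

Choosing $Y$ with only $q$, only $m$, or only $r$ coordinates gives (5.7).

In the capacitors $T^j_{0r_k}$ we have $\operatorname{Im}a\ge1/\ell$, so the $L^2$ norm of $E$ over their union is $O(W)$. The formula for the mean of $\mathbf n\cdot E$ in the preceding proof gives $\|r\|\lesssim\widetilde W$. Since $S$ is invertible, (5.8) follows from (5.7).

To prove (5.9), fix $\zeta\in C_c^\infty(Q)$ equal to $1$ on all the capacitors. In each $Q_j$ with $j\in\mathcal J$, put

$$\psi=\zeta^j\Big(u_j-\langle u_j\rangle_{K_0^j}-\eta\sum_\alpha X_\alpha(j)\theta^j_\alpha\Big),$$

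and let $\psi=0$ elsewhere. On $K^j_\alpha$ the bracket equals $u_j-\langle u_j\rangle_{K^j_\alpha}$. The Poincaré inequality, on the conductors and on the cells, gives

$$\|\nabla\psi\|_{\Omega_K}\lesssim\gamma^{1/2}\widetilde W,\qquad \|\nabla\psi\|+\eta^{-1}\|\psi\|\lesssim\gamma^{-1/2}\widetilde W .$$

By (5.3) and (5.2), the integral of $D\cdot\nabla\bar\psi$ is $O(\widetilde W^2)$ over each of $\Omega_\eta$, $\Omega_K$ and $\Omega_I$. Hence the same is true over $\Omega_T$, where $\nabla\psi=\nabla u_j-F_X$. Using (5.4), then Lemma 5.2 and (5.5), we get

$$\int_{\Omega_T}D\cdot\bar E=\int_{\Omega_T}D\cdot F_{\bar X}+O(\widetilde W^2)=\eta^3\sum_j\mathcal L(X,\bar X)+O(\widetilde W^2).$$

Now

$$\mathcal L(X,\bar X)=2\operatorname{Re}\big[\bar q\cdot(v-s\sigma)+\bar m\cdot(\mathcal C(X)-tb)+\bar r\cdot SZ\big]+AZ\cdot\bar Z+i|r|^2 .$$

So the sum is $O(\widetilde W^2)$ by (5.5), (5.7) and (5.8). On $\Omega_K\cup\Omega_I$ the coefficient $a$ is purely imaginary, and these sets contribute at most $W^2$. ∎

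### (c) The Macroscopic Field

The field $E$ need not be bounded in $L^2(\Omega)$. The next lemma shows that its averages are bounded, including those near $\partial\Omega$. Let $\mathcal J^\circ$ be the set of $j\in\mathcal J$ whose three neighbors $j+\mathbf e_l$ belong to $\mathcal J$.

**Lemma 5.4.** *There is a step function $\hat E$ such that $\|\hat E\|_{B'}\lesssim N$ and $\|E-\hat E\|_{H^{-1}(B')}=o(1)N$. In norms taken over $\mathcal J^\circ$,*

$$\|\hat E-v\|+\Big\|b-\sum_l\mathbf e_l\times\partial^\eta_l(s\sigma)\Big\|=o(1)N .\tag{5.10}$$

*Proof.* Let $U(j)$ be the mean of $u$ over $K^j_0$ if $j\in\mathcal J$, and over $Q_j$ otherwise. Define $\hat E(j)=(\partial^\eta_lU(j))_{l=1}^3+w_j$.

The Poincaré inequality gives $\|u-U\|\lesssim\eta\|\nabla u\|_B$ on the cells in a neighborhood of $B'$. Write

$$\partial_lu-\partial_l^\eta U=(\partial_l-\partial^\eta_l)u+\partial_l^\eta(u-U).$$

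Both terms are $O(\eta\|\nabla u\|_B)$ in $H^{-1}(B')$. Since $\|\nabla u\|_B\lesssim\gamma^{-1/2}N$, we obtain $\|E-\hat E\|_{H^{-1}(B')}\lesssim\eta\gamma^{-1/2}N$.

To bound $\hat E$, let $\Sigma$ be the ground–terminal square on the face between $Q_j$ and $Q_{j+\mathbf e_l}$. Compare $\langle u\rangle_\Sigma$ by (5.6) with the mean of $u$ on each side of $\Sigma$.

- On the side of $j+\mathbf e_l$, use the ground or the vacuum cell. The mean is $U(j+\mathbf e_l)$.
- On the side of $j$, use the vacuum cell if $j\notin\mathcal J$. The mean is $U(j)$.
- If $j\in\mathcal J$, use the terminal instead. The mean is $U(j)+\eta v_l(j)+O(\eta|w_j|)$.

These comparisons involve $\nabla u=E-w$ only on conductors and in vacuum, where its norm is $O(N)$. With (5.8), this gives $\|\hat E\|_{B'}\lesssim N$.

For $j\in\mathcal J^\circ$, apply (5.6) to $u_j$ on each pair of touching conductors. Up to sequences of norm $O(\gamma^{1/2}\widetilde W)$,

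$$v_l(j)=\eta^{-1}\big(\langle u_j\rangle_{K_0^{j+\mathbf e_l}}-\langle u_j\rangle_{K_0^j}\big)=\hat E_l(j),$$

$$\sigma_{ln}(j)-v_l(j)=\eta^{-1}\big(\langle u_j\rangle_{K_{\sigma_n}^{j+\mathbf e_l}}-\langle u_j\rangle_{K_0^{j+\mathbf e_l}}\big)=\sigma_n(j+\mathbf e_l).$$

In the last step we replaced $u_j$ by $u_{j+\mathbf e_l}$, using (5.4). Hence $\mathcal C(X)=\eta\sum_l\mathbf e_l\times\partial_l^\eta\sigma+O(\gamma^{1/2}\widetilde W)$. Insert this in (5.7) and divide by $t$. Since $\eta/t=s$ and $\gamma^{1/2}/t\to0$, we obtain (5.10). ∎

In particular, (2.2) gives

$$W^2\le\Big|\int f\cdot\bar E\Big|\lesssim N\|f\|_{H^1}.\tag{5.11}$$

### (d) Oscillating Test Fields

For $\phi\in H^1_0(B')^3$, extended by zero, put $\phi_j=\langle\phi\rangle_{Q_j}$ and

$$Z_\phi(j)=\Big(\phi_j,\ \sum_l\mathbf e_l\times\partial_l^\eta\phi_j\Big).$$

Then $\|Z_\phi\|\lesssim\|\phi\|_{H^1}$.

**Lemma 5.5.** *Uniformly in $\phi$,*

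$$\int_{B\setminus\Omega_\eta}E\cdot\phi-\int_B\operatorname{curl}E\cdot\operatorname{curl}\phi+\int_{\Omega_\eta}(A+iS^2)Z\cdot Z_\phi=\int f\cdot\phi+o(1)N\|\phi\|_{H^1}.\tag{5.12}$$

*Proof.* Assume $\|\phi\|_{H^1}=1$. Define states $Y(j)$, whose coordinates we mark with primes, by

$$(v',b')=Z_\phi(j),\qquad\sigma'=\phi_j/s,\qquad\sigma'_{ln}=(\phi_j)_l+(\phi_{j+\mathbf e_l})_n/s,\qquad q'=m'=0,\quad r'=0 .$$

Then $\|Y\|\lesssim1/s$. The constraints $v'=s\sigma'$ and $\mathcal C(Y)=tb'$ hold exactly, so that

$$\mathcal L(X,Y)=(AZ+Sr)\cdot Z_\phi .\tag{5.13}$$

Put $\Phi=\phi+\nabla\psi$, where

$$\psi=\sum_{\alpha\in\mathcal A'}\sum_j\big(\eta Y_\alpha(j)-\phi_j\cdot(x-\eta j)\big)\Theta^j_\alpha .$$

Here $j$ runs over $\mathcal J$ for interior nodes, and over $\mathcal J\cup\bigcup_l(\mathcal J+\mathbf e_l)$ for the ground and the signals. We have $\|\nabla\psi\|\lesssim1/s$ and $\|\psi\|\lesssim\eta/s=t$. By (2.1) and (5.3),

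$$\int D\cdot\Phi-\int\operatorname{curl}E\cdot\operatorname{curl}\phi=\int f\cdot\phi+O(tN).$$

We evaluate the first integral region by region.

*Conductors and capacitors.* On those of a cell $j\in\mathcal J$, the identity $\sum_\alpha\theta_\alpha=1$ gives

$$\phi_j\cdot(x-\eta j)+\psi=\sum_{\alpha\in\mathcal A}\big(\eta Y_\alpha(j)+h_\alpha\big)\theta^j_\alpha .$$

Here $h_\alpha=0$ for $\alpha\in\mathcal A'$, and $h_\alpha=(\phi_j-\phi_{j+\mathbf e_l})\cdot(x-\eta j-\eta\mathbf e_l)$ for $\alpha=v_l$ and $\alpha=\sigma_{ln}$. No factor $1/s$ occurs in $h_\alpha$. Hence $\|\Phi-F_Y\|_{\Omega_K\cup\Omega_T}\lesssim\eta$. By (5.2), Lemma 5.2, (5.13) and (5.7),

$$\int_{\Omega_K\cup\Omega_T}D\cdot\Phi=\int_{\Omega_\eta}(A+iS^2)Z\cdot Z_\phi+O\big((\eta\gamma^{-1/2}+\gamma^{1/2}/s)N\big).$$

*Insulator.* By (5.2), this region contributes $O(\gamma^{1/2}N/s)$.

*Vacuum.* Only the ground and signal terms of $\psi$ reach outside $\Omega_\eta$, and only from cells within distance $O(\eta)$ of $\partial\Omega$. By (5.1), $\|\nabla\psi\|_{B\setminus\Omega_\eta}\lesssim\eta^{1/2}/s$. So this region contributes $\int_{B\setminus\Omega_\eta}E\cdot\phi+O(\eta^{1/2}N/s)$.

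All the errors are $o(1)N$ by (4.1). ∎

### (e) Proof of Theorem 5.1

As in Bouchitté & Schweizer (2010), we first treat bounded sequences and then obtain the bound by contradiction.

Consider a sequence $\eta\to0$ along which $\Omega\in\mathcal O_L$ and $f$ may vary, with $f\rightharpoonup f_*$ in $H^1_0(B_L)$. After passing to a subsequence, the signed distance functions of the sets $\Omega$ converge locally uniformly to a function $d_*$. Put $\Omega_*=\{d_*<0\}$. By (5.1), the set $\{d_*=0\}$ has measure zero. Each compact subset of $\Omega_*$ is eventually covered by the closed cells of $\mathcal J^\circ$. Each compact subset of $\{d_*>0\}$ is eventually in vacuum. If $\Omega$ is fixed, then $\Omega_*=\Omega$.

*Step 1. If $N$ is bounded, then $E$ converges in $H^{-1}(B')$ to the solution of (2.4) for $(\Omega_*,f_*)$.*

Along a subsequence, $\hat E\rightharpoonup E_*$ in $L^2(B')$. By Lemma 5.4, $E\to E_*$ in $H^{-1}(B')$. In $|x|>L$ the fields $E$ are outgoing vacuum solutions that are bounded in $L^2(B\setminus B_L)$. By interior regularity and the Stratton–Chu formula, we may assume that they converge there in $C^\infty_{\rm loc}$ to an outgoing extension of $E_*$. Then $\operatorname{curl}E\rightharpoonup\operatorname{curl}E_*$ in $L^2(B)$. We claim that, weakly in $L^2$,

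$$E\,1_{B\setminus\Omega_\eta}\rightharpoonup E_*1_{B\setminus\Omega_*},\qquad Z\,1_{\Omega_\eta}\rightharpoonup(E_*,\operatorname{curl}E_*)1_{\Omega_*}.$$

Both sequences are bounded, so it suffices to identify their limits as distributions on $\{d_*\ne0\}$. For the first sequence this is immediate. For the second, (5.10) and (5.7) show that $v$ and $s\sigma$ converge to $E_*$ in $\Omega_*$. Then (5.10) shows that $b$ converges there to $\operatorname{curl}E_*$.

For smooth $\phi$, the sequence $Z_\phi$ tends uniformly to $(\phi,\operatorname{curl}\phi)$. So (5.12) becomes (2.4) in the limit. By uniqueness, the limit does not depend on the subsequence extracted in this step.

*Step 2. For small $\eta$ we have $N\lesssim\|f\|_{H^1}$.*

Otherwise there is a sequence as above with $N=1$ and $\|f\|_{H^1}\to0$. By (5.11), $W\to0$, and hence $\widetilde W\to0$. By Step 1, $E_*=0$. Thus $E\to0$ with all derivatives on $L+1\le|x|\le L+5$, and $\operatorname{curl}E\rightharpoonup0$ in $L^2(B)$. It follows that $w\rightharpoonup0$ in $H^1(B)$, so $w\to0$ in $L^2(B)$.

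Take $\phi=\chi\bar w$ in (5.12), where $0\le\chi\in C_c^\infty(B')$ and $\chi=1$ on $B_{L+1}$. This field is bounded in $H^1$ and tends to zero in $L^2$. Also $\|Z\|\to0$ by (5.8). Since $\operatorname{curl}\phi=\chi\operatorname{curl}\bar E+\nabla\chi\times\bar w$, we get $\int\chi|\operatorname{curl}E|^2\to0$. Hence $\|\operatorname{curl}E\|_B\to0$.

Now multiply (2.1) by $\bar E$ and integrate over $B$. The boundary term tends to zero, and so does the source term, by (5.11). Therefore

$$\|E\|^2_{B\setminus\Omega_\eta}=\|\operatorname{curl}E\|_B^2-\int_{\Omega_\eta}D\cdot\bar E+o(1).$$

The right side tends to zero by (5.9). Thus $N\to0$, a contradiction.

*Step 3. Conclusion.*

For fixed $\Omega$ and $f$, Steps 1 and 2 give existence for (2.4) and convergence. Suppose that the convergence is not uniform. Then there are $\eta_n\to0$ and data $(\Omega_n,f_n)$, converging as above, whose errors are bounded away from zero. Choose $\eta_n'\to0$ so fast that the errors at period $\eta_n'$, with the same data, tend to zero. By Steps 1 and 2, the fields at periods $\eta_n$ and $\eta'_n$ have the same limit. This is a contradiction. ∎

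### (f) Proof of Theorem 2.1

Take $\gamma=\eta\,\max(\tau_\eta/\eta,\ \eta)^{1/2}$. Then $\eta^2\ll\gamma\ll\eta$ and $\tau_\eta\ll\gamma$. Let $M^{(n)}=M$ if $M$ is strictly passive, and $M^{(n)}=M+iI/n$ otherwise. Choose $\eta_n\downarrow0$ such that, for $\eta\le\eta_n$, the circuit medium for $M^{(n)}$ has two properties.

- Its error in Theorem 5.1, with $L=n$, is at most $1/n$.
- All its values lie in $\mathcal G(\epsilon_\eta)$. This is possible by (4.5) and Lemma 3.1.

Fix $\eta\in(\eta_{n+1},\eta_n]$. The coefficient (4.4) on $Q$ is an H-limit of functions with values in $\{1,\epsilon_\eta\}$. By the Vitali covering theorem, every measurable subset of $Q$ is approximated in measure by finite unions of disjoint closed balls in $Q$. So we may assume that these functions equal $\epsilon_\eta$ exactly on such unions.

At this fixed $\eta$, the sets $\Omega\subset B_n$ give only finitely many sets $\Omega_\eta$. By Lemma 3.2 we can choose one union of balls $P_\eta$ that serves for all of them: for $f$ in the unit ball of $H_0^1(B_n)$, its fields differ from those of the circuit medium by at most $1/n$ in $H^{-1}(B_n)$.

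Given a bounded Lipschitz domain $\Omega$ and a source $f$, let $E^{(n)}$ be the effective field for $M^{(n)}$. For all large $n$ and $\eta\in(\eta_{n+1},\eta_n]$,

$$\|E_\eta-E^{(n)}\|_{H^{-1}(B_n)}\le\frac2n\|f\|_{H^1}.$$

If the effective field for $M$ exists, then $E^{(n)}$ converges to it in $H^{-1}_{\rm loc}$. Hence so does $E_\eta$. ∎

## 6. Absence of Magnetism above the Threshold

We now prove Theorem 2.2. Let $\Omega$ be a ball, and write

$$\mathcal M\phi=M_{11}\phi+M_{12}\operatorname{curl}\phi+\operatorname{curl}(M_{21}\phi+M_{22}\operatorname{curl}\phi).$$

*Step 1. For $\phi\in C_c^\infty(\Omega)^3$, the effective field with source $\mathcal M\phi$ exists and equals $\phi$.*

This is clear if $M$ is strictly passive. In general, write the effective field for $M+i\delta I$ as $\phi+\kappa_\delta$. The energy identity for $\kappa_\delta$ gives

$$\delta\|\kappa_\delta\|^2_{H(\operatorname{curl},\Omega)}+\|\kappa_\delta^\infty\|^2\le\delta\|\phi\|_{H(\operatorname{curl},\Omega)}\|\kappa_\delta\|_{H(\operatorname{curl},\Omega)} .$$

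So $\kappa_\delta$ is bounded in $H(\operatorname{curl},\Omega)$, and its far field tends to zero. The exterior problem for a ball with prescribed tangential trace is well posed, so $\kappa_\delta$ is bounded in $H_{\rm loc}(\operatorname{curl})$.

Any weak limit $\kappa$ solves (2.4) with $f=0$, and it vanishes outside $\Omega$ by Rellich's lemma. Hence $\mathcal M\kappa=0$ in all of $\mathbb R^3$. The symbol of $\mathcal M$ is invertible near the origin because $\det M_{11}\ne0$. The Fourier transform of $\kappa$ is entire, so $\kappa=0$.

*Step 2. Bounds on the fields.*

Take $\phi^1,\phi^2\in C_c^\infty(\Omega)^3$. Let $E^k$ and $D^k$ be the fields in the crystal with sources $f^k=\mathcal M\phi^k$. By hypothesis and Step 1, in the sense of distributions,

$$E^k\to\phi^k,\qquad D^k\to\mathcal Y\phi^k,\qquad\text{where }\mathcal Y=\mathcal M+\operatorname{curl}\operatorname{curl}.$$

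The right side of (2.2) is bounded, so $g_\eta\|p^k\|^2\lesssim1$. Put $\Lambda=1+g_\eta^{-1/2}$. By (2.3), the fields $E^k$, $D^k$ and $\operatorname{curl}E^k$ are $O(\Lambda)$ in $L^2(\Omega)$. We may therefore write $E^k=\nabla u^k+w^k$, with $u^k$ and $w^k$ of size $O(\Lambda)$ in $H^1(\Omega)$. The hypothesis on $g_\eta$ says that $\eta\Lambda^2\to0$.

*Step 3. Lattice averages.*

Let $\rho$ be a smooth mollifier supported in $B_\delta$. Let $\Omega'$ be the set of points of $\Omega$ at distance more than $2\delta$ from $\partial\Omega$. Define

$$\mathcal SV(x)=\eta^3\sum_{j\in\mathbb Z^3}\rho(\eta j)V(x-\eta j),\qquad\mathcal RV=\mathcal SV-\rho*V .$$

For small $\eta$, periodicity gives $\mathcal SD^k=a\,\mathcal SE^k$ in $\Omega'$. Therefore

$$\mathcal SD^1\cdot\mathcal SE^2=\mathcal SD^2\cdot\mathcal SE^1\quad\text{in }\Omega' .\tag{6.1}$$

By Poisson summation, $\mathcal R$ has the Fourier multiplier $\sum_{n\ne0}\hat\rho(\xi+2\pi n/\eta)$. Its modulus is at most $C_\rho\min(1,\eta(1+|\xi|))$. So $\mathcal R$ is bounded on $L^2$, and it has norm $O(\eta)$ from $H^1$ to $L^2$ and from $L^2$ to $H^{-1}$. These bounds localize, because the kernel of $\mathcal R$ is supported in $B_\delta$.

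Fix $h\in C_c^\infty(\Omega')$ and expand $\int h\,\mathcal SD^1\cdot\mathcal SE^2$ into four terms. The fields $\rho*D^1$ and $\rho*E^2$ converge in $C^\infty_{\rm loc}$, so the two mixed terms are $O(\eta\Lambda)$. Since $\operatorname{div}D^1=\operatorname{div}f^1$,

$$\int h\,\mathcal RD^1\cdot\mathcal RE^2=\int h\,\mathcal RD^1\cdot\mathcal Rw^2-\int\mathcal Ru^2\,\big(\nabla h\cdot\mathcal RD^1+h\,\mathcal R\operatorname{div}f^1\big)=O(\eta\Lambda^2).$$

The same estimates hold with the indices exchanged. Let $\eta\to0$ in (6.1), and then let $\delta\to0$. We obtain

$$\mathcal Y\phi^1\cdot\phi^2=\mathcal Y\phi^2\cdot\phi^1\quad\text{at every point of }\Omega .\tag{6.2}$$

*Step 4. The symbol.*

Near one point, take $\phi^1$ to be a plane wave and $\phi^2$ to be constant. Then (6.2) shows that the symbol of $\mathcal Y$ does not depend on $\xi$. Writing $[\xi]$ for the matrix of $\xi\times$, this symbol is

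$$M_{11}+i\big(M_{12}[\xi]+[\xi]M_{12}^T\big)-[\xi](M_{22}+I)[\xi].$$

The quadratic part vanishes, so the quadratic form of the symmetric matrix $M_{22}+I$ vanishes on every plane $\xi^\perp$. Hence $M_{22}=-I$.

The linear part equals $i\big[\big((\operatorname{tr}M_{12})I-M_{12}^T\big)\xi\big]$. It vanishes, so $M_{12}^T=(\operatorname{tr}M_{12})I$. Taking traces gives $M_{12}=0$. ∎

## 7. Effective Properties of Drude Crystals

### (a) Negative Index of Refraction

The law $M=\operatorname{diag}(\epsilon_{\rm eff}I,-\mu_{\rm eff}^{-1}I)$ is strictly passive whenever $\epsilon_{\rm eff}$ and $\mu_{\rm eff}$ have positive imaginary parts. Theorem 2.1 then gives convergence for every Lipschitz sample and every source, with no further assumption. In particular it applies to

$$\epsilon_{\rm eff}=\mu_{\rm eff}=-1+i\delta\qquad\text{for any }\delta>0,$$

which is the impedance-matched medium of Veselago (1968) with arbitrarily small absorption. The limit satisfies the standard transmission conditions, so the index governs refraction at the surface as well as propagation in the bulk. Lossless laws are covered whenever the effective problem has a limiting absorption solution.

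### (b) Collision Rate and Bandwidth

Fix $0<\omega_0<\omega_p$ in (1.1). Let $\eta=\omega_0d/c$, and let $\nu=\nu(\eta)>0$. At frequency $\omega=k\omega_0$, the operator $\operatorname{curl}\operatorname{curl}$ in (2.1) is multiplied by $k^{-2}$.

**Corollary 7.1.** *(i) If $\nu/\eta\to0$, then every law is realized at frequency $\omega_0$ by crystals of this metal. The fields in the same crystals have the same limit, in the sense of distributions, along any frequencies with $|\omega-\omega_0|=o(\nu)$.*

*(ii) If $\nu/\eta\to\infty$, then every law with $\det M_{11}\ne0$ that is realized at $\omega_0$ has $\mu_{\rm eff}=I$ and no magneto-electric coupling.*

*Proof.* We have $(\epsilon-1)^{-1}=-\omega(\omega+i\nu)/\omega_p^2$. So $g_\eta=\omega_0\nu/\omega_p^2$, and $\tau_\eta$ is comparable to $\nu$ when $\nu$ is small. Theorems 2.1 and 2.2 give everything except the statement about nearby frequencies.

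Let $G_k$ be the vacuum solution operator at frequency $k\omega_0$. On $L^2$ of a fixed ball it is symmetric for the bilinear pairing, and it is Lipschitz in $k$ near $k=1$. Let $T_k=(\epsilon-1)^{-1}-G_k$, acting on $L^2$ of the metal. Then $\|T_k^{-1}\|\lesssim1/\nu$ and $\|T_k-T_1\|\lesssim|k-1|=o(\nu)$.

Let $p_k$ and $p'_k$ be the polarizations for the source $f$ and for a smooth source $f'$. First suppose that

$$\|p_1\|+\|p_1'\|\lesssim\nu^{-1/2}.\tag{7.1}$$

Then $\|p_k\|\lesssim\nu^{-1/2}$ as well, by (2.3). We have $\int E_k\cdot f'=\int p_k\cdot G_kf'-\int G_kf\cdot f'$. Subtracting the same identity at $k=1$ and using symmetry gives

$$\Big|\int(E_k-E_1)\cdot f'\Big|\lesssim|k-1|\,(1+\|p_k\|)(1+\|p_1'\|)\lesssim|k-1|/\nu\to0 .$$

For a strictly passive law, (7.1) follows from (2.2), because the fields at $k=1$ converge for every source.

For a general law, let the window $|k-1|\le\beta_\eta\nu$, with $\beta_\eta\to0$, be given, and make the following further choice in section 5(f). By (5.11) and Step 2 of section 5(e), there are constants $C_n$, independent of $\eta$, such that the crystals built for $M^{(n)}$ satisfy $\|p_1\|\le C_n\nu^{-1/2}\|f\|_{H^1}$ for $f\in H_0^1(B_n)$ and small $\eta$. Take $\eta_n$ so small that this bound holds and $(1+C_n)^2\beta_\eta\le1/n$ for $\eta\le\eta_n$. The estimate above then gives the conclusion throughout that window. Thus, for laws that are not strictly passive, the crystals in (i) are chosen after the window is prescribed. ∎

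Consequently, for any prescribed relative bandwidth that is $o(d/\lambda)$, there are a collision rate and a family of crystals with a negative index over that whole band.

### (c) The High-Contrast Scaling

Theorem 2.1 places no upper bound on $|\epsilon_\eta|$. It therefore applies in the scaling $\omega_p=c/d$ of Fortes *et al.* (2010), provided that $0<\nu/\omega=o(\eta)$. In three dimensions, that scaling is thus compatible with every passive reciprocal law once the cell may depend on $\eta$. Our two theorems match only when the permittivity stays bounded. We have not determined the optimal loss condition when $|\epsilon_\eta|\to\infty$, nor the set of laws attainable when $\tau_\eta/\eta$ has a finite positive limit.
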